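# Nonoscillatory phase functions for all analytic linear systems, and a polynomial-time solver

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $y'=A(t)y$ be a system of dimension $n$ whose coefficient matrix is holomorphic and of norm at most $\lambda$ in a fixed neighbourhood of an interval. We prove that the interval splits into $\operatorname{poly}(n,\log\lambda)$ pieces, on each of which there is an exact fundamental matrix $T\operatorname{diag}(e^{\theta_j})$ with nonoscillatory $T$ and $\theta_j$. Nothing is assumed about eigenvalues, Jordan structure or turning points. We deduce that linear systems with rational coefficients can be solved, with certified backward error, in expected time polynomial in the bit length of the input and the number of digits requested. The phases come from the spectrum of the Higgs field of a harmonic metric attached to the equation.

## 1. Introduction

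Bremer and Rokhlin [1], improving on [2], showed that the solutions of $y''+\lambda^2qy=0$ are represented by a nonoscillatory phase function up to an error $O(\lambda^{-1}e^{-\mu\lambda})$. They assume that $q>0$ and that a Schwarzian derivative built from $q$ has Fourier transform $O(e^{-\mu|\xi|})$. Their aim was to avoid the cost of standard solvers, which grows linearly in $\lambda$.

The general question behind their work is this. Does every linear equation with large, slowly varying coefficients have such a representation, and can it provably be found quickly? We answer both parts affirmatively for analytic coefficients.

### Previous results

- **Second order, no turning points.** Frequency-independent solvers are given in [3, 4, 5]. Agocs and Barnett [4] prove exponentially small residual bounds for analytic coefficients. Stojimirovic and Bremer [5] prove convergence of a Newton method for $q\ge q_{\min}>0$ and large $\lambda$.
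- **Second order, turning points.** Bremer [6] treats these numerically. Chow and Bremer [7] prove existence and convergence results for a simple turning point, and note that their analysis does not cover turning points of higher order.
- **Higher order equations and systems.** The solvers of Aubry–Bremer [8] and Hu–Bremer [9] work on intervals where the eigenvalues are distinct. The authors of [9] report that conditioning deteriorates as $n$ grows. Classical turning point theory [10] concerns a fixed family of equations as $\lambda\to\infty$, with constants depending on the family.
- **General complexity bounds.** A fixed equation with polynomial coefficients can be solved in time quasi-linear in the number of digits [11]. The uniform bound in [12] is polynomial in the time horizon, which plays the role of $\lambda$. The quantum algorithm of [13] for slowly varying analytic Hamiltonians, designed for very large $n$, has cost nearly linear in $\lambda$.

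I know of no earlier bound polynomial in $\log\lambda$ that holds uniformly over all analytic systems, even of a fixed dimension $n\ge2$.

### New results

Write $D(z,r)$ for an open disc and $\mathbb D=D(0,1)$. For an interval $I$ with midpoint $m_I$ and length $|I|$, put $D_I=D(m_I,2|I|)$. The letters $C,c$ denote positive absolute constants. Throughout, $\lambda\ge2$ and $\ell=\log(2n\lambda)$.

**Theorem 1.** *Let $A$ be an $n\times n$ matrix function, holomorphic near $\overline{\mathbb D}$, with $\|A\|\le\lambda$ on $\overline{\mathbb D}$. Repeated bisection partitions $[-\frac12,\frac12]$ into at most $Cn^{26}\ell^3$ intervals $I$, with $|I|\ge(2n\lambda)^{-C}$ and $D_I\subset\mathbb D$, such that on each $D_I$ the system $y'=Ay$ has a fundamental matrix*
$$T(z)\operatorname{diag}\big(e^{\theta_1(z)},\dots,e^{\theta_n(z)}\big)$$
*with $T$ and $\theta_j$ holomorphic and*
$$\|T\|,\ \|T^{-1}\|\le\exp(Cn^{51}\ell^4),\qquad |\theta_j'|\le4\sqrt n\,\lambda^2 .$$

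By Cauchy's estimates, $T$ and $\theta_j$ agree on $I$, to within $\varepsilon$, with polynomials of degree $O(n^{51}\ell^4+\log\frac1\varepsilon)$. This is the sense in which they are nonoscillatory. For scalar equations no amplitude is needed.

**Theorem 2.** *Consider $y^{(n)}+a_1y^{(n-1)}+\dots+a_ny=0$, with $a_k$ holomorphic near $\overline{\mathbb D}$ and $|a_k|\le\lambda^k$ on $\overline{\mathbb D}$.*

*(a) The interval $[-\frac12,\frac12]$ splits into at most $(n\ell)^C$ intervals $I$ such that each $D_I$ carries a basis of solutions $e^{\psi_1},\dots,e^{\psi_n}$ with $\psi_j$ holomorphic and $|\psi_j'|\le(2n\lambda)^C$. The matrix $\big(\lambda^{-k}e^{-\psi_j}(e^{\psi_j})^{(k)}\big)_{0\le k<n,\,1\le j\le n}$ and its inverse have norm at most $\exp((n\ell)^C)$.*

*(b) For $n=2$ and large $\lambda$, some such equations require at least $c\log^2\lambda$ intervals.*

So the polylogarithmic count cannot be replaced by a constant.

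**Theorem 3.** *Let $A\in\mathbb Q(i)(t)^{n\times n}$ have no pole on $[0,1]$. Suppose it is given by listing all coefficients of its numerators and denominators in binary, with total length $L\ge2$. Let $p\ge1$ be an integer.*

*(a) A randomized algorithm that never errs finds, in an expected $(L+p)^{O(1)}$ bit operations, a partition of $[0,1]$ and, on each piece, a polynomial matrix $T$ and rational functions $r_1,\dots,r_n$ with the following property. On that piece, $T\operatorname{diag}(e^{\int r_j})$ is an exact fundamental matrix of a system $y'=\tilde Ay$ with $\|\tilde A-A\|\le2^{-p}$.*

*(b) Suppose we are also given an integer $\Gamma$ such that the propagator of $y'=Ay$ satisfies*
$$\|U(t,s)\|\le\Gamma e^{g(t)-g(s)}\qquad(0\le s\le t\le1)$$
*for some continuous real function $g$ with $g(0)=0$, which need not be known. Then $U(1,0)$ can be computed in floating-point form, with error at most $2^{-p}e^{g(1)}$, in expected time $(L+p+\log\Gamma)^{O(1)}$.*

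Here $\|A\|$ may be exponentially large in $L$. Coefficients that are holomorphic in a fixed neighbourhood of $[0,1]$, and can be evaluated in polynomial time, reduce to this case by Chebyshev interpolation.

For example, (b) applies with $\Gamma=1$ and $g=0$ whenever $A+A^*\le0$. Thus an analytic Schrödinger equation $iy'=\lambda\mathcal H(t)y$ can be solved to accuracy $\varepsilon$ in expected time $\operatorname{poly}(n,\log\lambda,\log\frac1\varepsilon)$, with no spectral gap assumption.

The exponents are not optimized, and the algorithm is not meant as a practical competitor to [3–9] where those apply.

### Method

We attach a harmonic metric to the equation and use the eigenvalues of its Higgs field in place of those of $A$. Links between harmonic maps and WKB analysis are developed in [14]. The asymptotic decoupling of harmonic bundles is due to Simpson [15] and Mochizuki [16]; see also Sagman–Smillie [17]. Those estimates start from a given Higgs field of fixed rank.

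Two new estimates are needed here. The first is a version of Simpson's main estimate with constants polynomial in the rank (Sections 3–4). The second says that the harmonic metric lies within distance $\operatorname{poly}(n,\log\lambda)$ of the Euclidean one (Section 5). The algorithm combines the eigenring method of differential algebra [18] with Levin's idea [19] of finding slowly varying solutions by linear algebra.

## 2. Harmonic metrics

Let $H(z)$ be a smooth positive definite Hermitian matrix on a plane domain. It defines an inner product $\langle u,v\rangle=v^*Hu$, a norm $|v|_H$ and an adjoint $B^\dagger=H^{-1}B^*H$, all depending on $z$. For matrices, $\|B\|_H$ is the operator norm and $|B|_H^2=\operatorname{tr}B^\dagger B$. With $\partial=\partial/\partial z$, put
$$\phi=\tfrac12H^{-1}\partial H,\qquad\text{so that}\qquad\phi^\dagger=\tfrac12H^{-1}\bar\partial H .$$
For a vector $w(s)$ along a path $z(s)$,
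$$\tfrac{d}{ds}|w|_H^2=2\operatorname{Re}\langle\dot w,w\rangle+4\operatorname{Re}\big(\dot z\langle\phi w,w\rangle\big).\tag{1}$$

We call $H$ *harmonic*, with *Higgs field* $\phi$, if $\bar\partial\phi+\partial\phi^\dagger=0$. This is the harmonic map equation into the nonpositively curved space $GL_n(\mathbb C)/U(n)$. Since $\bar\partial\phi-\partial\phi^\dagger=2[\phi,\phi^\dagger]$ holds identically, it is equivalent to
$$\bar\partial\phi=[\phi,\phi^\dagger].\tag{2}$$

From now on $H$ is harmonic. We record four standard facts.

**(H1)** *The characteristic polynomial of $\phi$ has holomorphic coefficients.* Indeed, (2) gives $\bar\partial\operatorname{tr}\phi^k=0$.

**(H2)** *The logarithm of the norm of a nonzero constant vector, or of a nonzero constant linear functional, is subharmonic.* For $f=|v|_H^2$ we have $\partial f=2\langle\phi v,v\rangle$ and, by (2), $\partial\bar\partial f=2|\phi v|_H^2+2|\phi^\dagger v|_H^2$. Hence $f\,\partial\bar\partial f\ge|\partial f|^2$. For functionals, use the dual metric $(H^{-1})^{\mathsf T}$, which is harmonic with Higgs field $-\phi^{\mathsf T}$.

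**(H3)** Define derivations on matrix functions by
$$\nabla B=\partial B+[\phi,B],\qquad\bar\nabla B=\bar\partial B+[\phi^\dagger,B].$$
Direct computation gives $\partial\operatorname{tr}B=\operatorname{tr}\nabla B$, $\ \bar\partial\operatorname{tr}B=\operatorname{tr}\bar\nabla B$, and
$$(\nabla B)^\dagger=\bar\nabla(B^\dagger),\qquad\bar\nabla\phi=0,\qquad(\bar\nabla\nabla-\nabla\bar\nabla)B=[[\phi,\phi^\dagger],B].$$

**(H4)** *If $\bar\nabla B=0$ and $[\phi,B]=0$, then $\partial\bar\partial|B|_H^2=|\partial B|_H^2+|\bar\partial B|_H^2$.* By (H3) and the Jacobi identity, the left side equals
$$|\nabla B|_H^2+\operatorname{tr}\big(B^\dagger[\phi,[\phi^\dagger,B]]\big)=|\nabla B|_H^2+|[\phi^\dagger,B]|_H^2 .$$
Here $\nabla B=\partial B$ and $[\phi^\dagger,B]=-\bar\partial B$.

We use one existence theorem. *Every smooth map from $\partial\mathbb D$ to the positive definite Hermitian matrices extends to a harmonic $H$ that is smooth on $\overline{\mathbb D}$.* This is Hamilton's solution of the Dirichlet problem for nonpositively curved targets with convex boundary [20], applied to a large geodesic ball; see also [21].

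Let $A$ be as in Theorem 1, and let $Y$ be a fundamental matrix. Take the harmonic $H$ with $H=Y^*Y$ on $\partial\mathbb D$, and define $h$ by $H=Y^*hY$.

**Lemma 4.** *On $\overline{\mathbb D}$,*
$$e^{-\lambda^2(1-|z|^2)}\le h\le e^{\lambda^2(1-|z|^2)}\qquad\text{and}\qquad|\phi|_H\le\sqrt n\,\lambda^2 .$$

*Proof.* For constant $v\ne0$ we have $\partial\bar\partial\log|Yv|^2\le|AYv|^2/|Yv|^2\le\lambda^2$. So, by (H2),
$$\log|v|_H^2-\log|Yv|^2-\lambda^2(1-|z|^2)$$
is subharmonic. It vanishes on $\partial\mathbb D$, which gives the upper bound on $h$. The same argument for $(H^{-1})^{\mathsf T}$, $(Y^{-1})^{\mathsf T}$ and $-A^{\mathsf T}$ gives the lower bound.

On $\partial\mathbb D$ we have $h=1$, and these bounds show that the radial derivative of $h$ has norm at most $2\lambda^2$. Hence $\|\partial h\|\le\lambda^2$ there. Since $Y\phi Y^{-1}=\frac12(h^{-1}\partial h+A)$, we get $|\phi|_H\le\sqrt n\lambda^2$ on $\partial\mathbb D$. By (H4), $|\phi|_H^2$ is subharmonic. ∎

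## 3. A measure of non-normality

For an operator $M$ on an $n$-dimensional inner product space, with eigenvalues $m_1,\dots,m_n$, set
$$W(M)=\log\det(1+M^\dagger M)-\sum_j\log(1+|m_j|^2).$$

**Lemma 5.**

*(a) $W(M)\ge0$, and $W(M^{-1})=W(M)$ if $M$ is invertible.*

*(b) If $1+MM^\dagger\le e^\beta(1+M^\dagger M)$ with $\beta\ge0$, then $W(M)\le n^2\beta/2$.*

*(c) Suppose all $|m_j|\le1$ and $W(M)\le\epsilon\le1/20$. Then $\|M\|\le2$. In any orthonormal basis making $M$ upper triangular, its strictly upper part has squared Hilbert–Schmidt norm at most $20\epsilon$.*

*Proof.* Take an orthonormal basis making $M$ upper triangular. Let $M_k$ be the leading $k\times k$ block, and write
$$M_{k+1}=\begin{pmatrix}M_k&b_k\\0&m_{k+1}\end{pmatrix},\qquad d_k=\det(1+M_k^*M_k)=\det(1+M_kM_k^*).$$
Taking a Schur complement in $1+M_{k+1}^*M_{k+1}$ gives
$$d_{k+1}=d_k(1+|m_{k+1}|^2)(1+\alpha_k),\qquad\alpha_k=\frac{b_k^*(1+M_kM_k^*)^{-1}b_k}{1+|m_{k+1}|^2}.$$
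Thus $W=\sum_{k<n}\log(1+\alpha_k)\ge0$. Inverting $M$ subtracts $\log|\det M|^2$ from both terms in the definition of $W$. This proves (a).

For (b), the leading $k\times k$ block of $1+MM^*$ dominates $1+M_kM_k^*+b_kb_k^*$. The leading block of $1+M^*M$ equals $1+M_k^*M_k$. Fischer's determinant inequality for $1+M_{k+1}M_{k+1}^*$ therefore gives
$$d_{k+1}\le\det(1+M_kM_k^*+b_kb_k^*)\,(1+|m_{k+1}|^2)\le e^{k\beta}d_k(1+|m_{k+1}|^2).$$
So $\log(1+\alpha_k)\le k\beta$. Now sum over $k$.

For (c), we have $\sum\alpha_k\le e^\epsilon-1\le2\epsilon$. If $\|M_k\|\le2$, then $|b_j|^2\le10\alpha_j$ for all $j\le k$. Hence $\sum_{j\le k}|b_j|^2\le20\epsilon\le1$, and so $\|M_{k+1}\|\le2$. Induction finishes the proof. ∎

**Lemma 6.** *Let $H$ be harmonic and $\xi$ a holomorphic scalar function on $D(z_0,R)$. Let $M=\phi-\xi$ have eigenvalues $m_j(z)$. Suppose that for some constant $u_0$,*
$$\Big|\sum_j\log(1+|m_j(z)|^2)-u_0\Big|\le\epsilon\quad\text{on }D(z_0,R).$$
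*Then $W(M(z_0))\le2\epsilon+2n^4/R^2$, with $W$ computed in the metric $H$.*

*Proof.* Put $X=1+M^\dagger M$, $\tilde X=1+MM^\dagger$ and $S=\nabla M$. By (H3),
$$\nabla X=M^\dagger S,\qquad\bar\nabla X=S^\dagger M,\qquad\bar\nabla S=[\tilde X-X,M].$$
Also $MX^{-1}M^\dagger=1-\tilde X^{-1}$. Differentiating $\partial\log\det X=\operatorname{tr}(X^{-1}M^\dagger S)$ gives
$$\partial\bar\partial\log\det X=\operatorname{tr}\big(X^{-1}S^\dagger\tilde X^{-1}S\big)+\operatorname{tr}\big(X^{-1}\tilde X+\tilde X^{-1}X-2\big).$$

The first trace is nonnegative. The eigenvalues of $X^{-1}\tilde X$ are positive with product $1$; let $e^\beta$ be the largest. By Lemma 5(b), the second trace is at least
$$e^\beta+e^{-\beta}-2\ge\beta^2\ge4n^{-4}W(M)^2 .$$

Let $u=\log\det X-u_0-\epsilon$, so that $u\le W(M)\le u+2\epsilon$. With $k=16n^{-4}$ we have shown that $\Delta u\ge k\max(u,0)^2$.

We finish with the Keller–Osserman barrier. For $r<R$, the function
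$$v=\frac{24r^2}{k(r^2-|z-z_0|^2)^2}$$
satisfies $\Delta v\le kv^2$ on $D(z_0,r)$ and tends to infinity at the boundary. At a positive maximum of $u-v$ we would have $0\ge\Delta(u-v)\ge k(u^2-v^2)>0$. Hence $u\le v$. Letting $r\to R$ gives $u(z_0)\le\frac32n^4/R^2$. ∎

## 4. Local diagonalization

**Proposition 7.** *There is an absolute constant $c_0\in(0,\frac1{100})$ with the following property. Put $\eta=c_0n^{-8}$ and $K=4n^2$. Let $H$ be harmonic and $\nu_1,\dots,\nu_n$ holomorphic on $D(0,1/\eta)$. Write $\nu_{jk}=\nu_j-\nu_k$, and suppose that at each point of this disc:*

1. *the eigenvalues of $\phi(z)$ can be labelled $\mu_j(z)$ so that $|\mu_j(z)-\nu_j(z)|\le\eta$;*
2. *$|\nu_{jk}(z)-\nu_{jk}(0)|\le\eta(1+|\nu_{jk}(0)|)$ for all $j,k$.*

*Then there are a basis $y_1,\dots,y_n$ of $\mathbb C^n$ and holomorphic functions $\theta_j$, with each $\theta_j'\in\{2\nu_1,\dots,2\nu_n\}$, such that*
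$$K^{-1}|a|\le\Big|\sum_ja_je^{-\theta_j(z)}y_j\Big|_H\le K|a|\qquad(|z|<\eta,\ a\in\mathbb C^n).\tag{3}$$

*Proof.* The constants $C$ below do not depend on $c_0$, which we take sufficiently small.

**Step 1: spectral projections are almost constant.** Let $\Omega_1,\dots,\Omega_m$ be the components of $\bigcup_jD(\nu_j(0),2)$. Relabel so that $\nu_k(0)\in\Omega_k$ for $k\le m$. The contour $\Gamma_k=\partial\Omega_k-\nu_k(0)$ has length at most $4\pi n$, and $|\zeta|\le4n$ on it.

For $\zeta\in\Gamma_k$ put $M_\zeta=\phi-\nu_k-\zeta$. Its eigenvalues are $b_j+e_j(z)$, where
$$b_j=\nu_{jk}(0)-\zeta,\qquad|b_j|\ge2,\qquad|e_j|\le\eta(2+4n+|b_j|)\le4n\eta|b_j| .$$
In particular $|b_j+se_j|\ge1$ for $0\le s\le1$. So $\mu_j(z)-\nu_k(z)$ is enclosed by $\Gamma_k$ exactly when $\nu_j(0)\in\Omega_k$. The spectral projections
$$\pi_k=-\frac1{2\pi i}\oint_{\Gamma_k}M_\zeta^{-1}\,d\zeta$$
therefore have constant ranks and sum to $1$. They commute with $\phi$ and satisfy $\bar\nabla\pi_k=0$.

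Apply Lemma 6 with $u_0=\sum\log(1+|b_j|^2)$, $\epsilon=Cn^2\eta$ and $R=1/(2\eta)$. It gives
$$W(M_\zeta^{-1})=W(M_\zeta)\le Cn^2\eta\qquad\text{for }|z|\le2 .$$

Fix such a $z$, and an $H$-orthonormal basis making $\phi(z)$ upper triangular. By Lemma 5(c), $\|M_\zeta^{-1}\|_H\le2$, and the strictly upper part of $M_\zeta^{-1}$ has Hilbert–Schmidt norm at most $Cn\sqrt\eta$. The diagonal entries of $\pi_k$ are $0$ or $1$. Integrating $M_\zeta^{-1}$ and $\zeta M_\zeta^{-1}$ over $\Gamma_k$ gives
$$0\le|\pi_k|_H^2-\operatorname{rank}\pi_k\le Cn^4\eta,\qquad\|\pi_k\|_H\le2,\qquad\|(\phi-\nu_k)\pi_k\|_H\le16n^2.\tag{4}$$

Multiply (H4) for $\pi_k$ by a fixed cutoff function that is supported in $D(0,2)$ and equals $1$ on $\mathbb D$. Integrating by parts and using (4), we get
$$\int_{\mathbb D}\big(|\partial\pi_k|_H^2+|\bar\partial\pi_k|_H^2\big)\le Cn^4\eta .$$
Put $g_k=|\partial\pi_k|_H+|\bar\partial\pi_k|_H$ and $g=\sum_kg_k$. Then $\|g\|_{L^2(\mathbb D)}\le Cn^3\sqrt\eta$.

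**Step 2: a good rhombus.** Let $\gamma=1/(10n^2)$. For distinct $k,l\le m$ we have $|\nu_{kl}(0)|\ge4$. The unit complex numbers $\omega$ with $|\operatorname{Re}(\omega\nu_{kl}(0))|<3\gamma|\nu_{kl}(0)|$ form a set of arc length at most $6\pi\gamma$. There are fewer than $n^2/2$ pairs, so some $\omega$ avoids all these sets.

Order the components so that $\operatorname{Re}(\omega\nu_k(0))$ decreases with $k$. By hypothesis 2,
$$\operatorname{Re}\big(\omega(1\pm i\gamma)\nu_{kl}(z)\big)\ge(2\gamma-4\eta)|\nu_{kl}(0)|>0\qquad(k<l\le m).\tag{5}$$

Let $Q_s=\{\omega(x+iy):|x|+|y|/\gamma\le s\}$ and $s_0=1/(2000n^3)$. The function $|x|+|y|/\gamma$ has gradient at most $2/\gamma$, and $Q_{2s_0}$ has area $8\gamma s_0^2$. By the coarea formula and Cauchy–Schwarz, some $s\in[s_0,2s_0]$ satisfies
$$\int_{\partial Q_s}g\,|dz|\le6\gamma^{-1/2}\|g\|_{L^2(\mathbb D)}\le C\sqrt{c_0}\le\tfrac16 .$$
Fix $Q=Q_s$. It contains $D(0,\eta)$ and has perimeter at most $10s_0$. Hence the numbers
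$$\kappa_k=\int_{\partial Q}(g_k+32n^2)\,|dz|$$
satisfy $\sum_k\kappa_k\le\frac13$.

The boundary $\partial Q$ consists of two paths from $z_-=-s\omega$ to $z_+=s\omega$. Put $\vartheta_k(z)=2\int_{z_-}^z\nu_k$ and $u_k=\operatorname{Re}\vartheta_k$. By (5), $u_k-u_l$ increases along both paths when $k<l$.

**Step 3: a Levinson-type boundary value problem** (compare [22]). Let $y$ be a constant vector. Apply (1) to $w=\pi_ly$ and use (4). Along either path, parametrized by arc length $\tau$, we get almost everywhere
$$\Big|\frac d{d\tau}\big(e^{-u_l}|\pi_ly|_H\big)\Big|\le e^{-u_l}(g_l+32n^2)\,|y|_H .\tag{6}$$

Fix $k$ and a vector $v$ in the range of $\pi_k(z_-)$. Write $\|v\|$ for its $H(z_-)$-norm. Impose on $y$ the $n$ linear conditions
$$\pi_l(z_+)y=0\ \ (l<k),\qquad\pi_k(z_-)y=v,\qquad\pi_l(z_-)y=0\ \ (l>k).$$

Suppose $y$ satisfies them, and let $\mathfrak m=\max_{\partial Q}e^{-u_k}|y|_H$. Integrate (6) forward from $z_-$ if $l\ge k$, and backward from $z_+$ if $l<k$. In each case $u_k-u_l$ is nondecreasing in the direction of integration. So on all of $\partial Q$,
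$$e^{-u_k}|\pi_ly|_H\le\kappa_l\mathfrak m\quad(l\ne k),\qquad\big|e^{-u_k}|\pi_ky|_H-\|v\|\big|\le\kappa_k\mathfrak m .\tag{7}$$
Summing gives $\mathfrak m\le\|v\|+\mathfrak m/3$, so $\mathfrak m\le\frac32\|v\|$. In particular $v=0$ forces $y=0$. The square linear system therefore has a unique solution $y=S_kv$ for every $v$.

Choose an $H(z_-)$-orthonormal basis of the range of each $\pi_k(z_-)$. Let $y_1,\dots,y_n$ be the images of these vectors under the corresponding $S_k$, and let $\theta_j$ be the corresponding $\vartheta_k$. For $a\in\mathbb C^n$ we can write
$$w=\sum_ja_je^{-\theta_j}y_j=\sum_ke^{-\vartheta_k}S_kv_k,\qquad\sum_k\|v_k\|\ge|a| .$$
On $\partial Q$, (7) gives $|\pi_lw|_H\ge\|v_l\|-\frac32\kappa_l\sum_k\|v_k\|$. Summing over $l$ and using (4), we obtain $2n|w|_H\ge\frac12|a|$.

So the $y_j$ form a basis. With $y^j$ the dual basis, we have on $\partial Q$
$$|e^{-\theta_j}y_j|_H\le\tfrac32,\qquad|e^{\theta_j}y^j|_H\le4n .$$
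By (H2) and the maximum principle, both bounds hold throughout $Q$. They imply (3). ∎

## 5. Proof of Theorem 1

We use the following count several times.

**Lemma 8.** *Let $J$ be an interval, $Z\subset\mathbb C$ a finite set, $P\ge1$ and $0<\delta\le\frac12$. Repeated bisection partitions $J$ into at most $1+CP\,\#Z\log(P/\delta)$ intervals $I$ with*
$$\tfrac12\delta|J|\le P|I|\le\max\{\delta|J|,\operatorname{dist}(m_I,Z)\}.$$

*Proof.* Bisect whenever the upper bound fails. This happens in at most $1+\log_2(P/\delta)$ generations, and to at most $(2P+1)\#Z$ intervals in each. ∎

Let $Y,H,h$ be as in Lemma 4, and set
$$\Lambda=4\sqrt n\lambda^2,\qquad\delta=1/\Lambda,\qquad P=8\eta^{-3}\log\Lambda\le Cn^{24}\ell .$$
Let $G(z,\zeta)=\log\big|\frac{1-\bar\zeta z}{z-\zeta}\big|$ be the Green function of $\mathbb D$. Fix $z_0\in\mathbb D$.

**Step 1: few effective turning points.** Let $\chi(z,\xi)=\det(\xi-\phi(z))$. Its discriminant in $\xi$ may vanish identically, so we perturb it. The discriminant of $\chi(z_0,\cdot)-\tau$ is a polynomial in $\tau$ of degree $n-1$ with leading coefficient $\pm n^n$. Choose $\tau$ with $|\tau|=1$ at which it has modulus at least $1$.

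For $0\le s\le1$, every root of $\chi(z,\cdot)-s\tau$ is within distance $1$ of an eigenvalue of $\phi(z)$. By continuity in $s$, the roots $\tilde\mu_j$ of $\chi(z,\cdot)-\tau$ can be matched with the eigenvalues to within $2n$. Also $|\tilde\mu_j|\le\Lambda/4+1<\Lambda/2$.

The discriminant of $\chi(z,\cdot)-\tau$ is holomorphic in $z$ by (H1), and bounded by $\Lambda^{n^2}$. Let $Z\subset\mathbb D$ be its zero set. Jensen's formula gives
$$\sum_{a\in Z}G(z_0,a)\le n^2\log\Lambda .\tag{8}$$
Define the 1-Lipschitz function
$$\rho(z)=\max\{\delta,\operatorname{dist}(z,Z\cup\partial\mathbb D)\}.$$

**Step 2: diagonalization relative to $h$.** *Claim: if $|z_1|\le1-\delta$, then $D(z_1,\rho(z_1)/P)$ carries a fundamental matrix $T\operatorname{diag}(e^{\theta_j})$, with $T$ and $\theta_j$ holomorphic, such that*
$$|\theta_j'|\le\Lambda,\qquad\|(h^{1/2}T)^{\pm1}\|\le K .\tag{9}$$

It suffices to obtain (3) on this disc with $|\theta_j'|\le\Lambda$. We then let $T$ have columns $e^{-\theta_j}Yy_j$. Write $\rho=\rho(z_1)$.

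If $\rho=\delta$, take $\theta_j=0$ and an $H(z_1)$-orthonormal basis. By (1) and Lemma 4, $\log|y|_H$ is $\Lambda/2$-Lipschitz for each constant $y\neq0$, so (3) holds.

Otherwise the $\tilde\mu_j$ are holomorphic and pairwise distinct on $D(z_1,\rho)$. For $f=\tilde\mu_j-\tilde\mu_k$ with $j\ne k$, the function $\log(\Lambda/|f|)$ is positive and harmonic. The gradient estimate for such functions gives, on $D(z_1,\rho/2)$,
$$|f'|\le\frac4\rho|f|\log\frac\Lambda{|f|}\le\frac{4\log\Lambda}\rho(1+|f|).$$
Put $\sigma=\eta^2\rho/(8\log\Lambda)$. For $|z-z_1|<\sigma/\eta$, Gronwall's inequality gives
$$|f(z)-f(z_1)|\le(e^{\eta/2}-1)(1+|f(z_1)|)\le\eta(1+|f(z_1)|).$$

The rescaled metric $H(z_1+\sigma\,\cdot)$ is harmonic with Higgs field $\sigma\phi$. Since $2n\sigma\le\eta$, it satisfies both hypotheses of Proposition 7 with $\nu_j=\sigma\tilde\mu_j$. We obtain (3) on the disc of radius $\eta\sigma=\rho/P$. In the variable $z$, each $\theta_j'$ equals some $2\tilde\mu_k$. This proves the claim.

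**Step 3: $h$ is close to the identity.** Let $w=\log\max\{\|h^{1/2}\|,\|h^{-1/2}\|\}$. On each disc of Step 2, (9) shows that $w$ differs by at most $\log K$ from the subharmonic function $\log\max\{\|T\|,\|T^{-1}\|\}$. Write $\mathcal M$ for the mean over the circle with centre $z_1$ and radius $\rho(z_1)/(2P)$. Then
$$\mathcal Mw\ge w(z_1)-2\log K\qquad(|z_1|\le1-\delta).$$

We compensate for this defect with the potential
$$V(z)=\frac1{2\pi}\int_{\mathbb D}G(z,\zeta)\rho(\zeta)^{-2}\,d^2\zeta\ \ge0 .$$
It is continuous on $\overline{\mathbb D}$ and satisfies $\Delta V=-\rho^{-2}$. Inside the circle $\rho\le2\rho(z_1)$, so
$$\mathcal MV\le V(z_1)-\frac1{64P^2}.$$

Thus $F=w-200P^2(\log K)V$ satisfies $\mathcal MF>F(z_1)$ whenever $|z_1|\le1-\delta$. Its maximum over $\overline{\mathbb D}$ is therefore attained where $|z|>1-\delta$. There Lemma 4 gives $F\le w\le\lambda^2\delta\le1$. Hence
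$$w(z_0)\le1+200P^2(\log K)\,V(z_0).\tag{10}$$

To bound $V(z_0)$, put $d(\zeta)=1-|\zeta|$. Either $\operatorname{dist}(\zeta,Z)\ge d(\zeta)/2$, or the point $a\in Z$ nearest to $\zeta$ satisfies $|\zeta-a|<d(\zeta)/2<d(a)$. So
$$\rho(\zeta)^{-2}\le\frac4{\max\{\delta,d(\zeta)\}^2}+\sum_{a\in Z}\frac{\mathbf 1_{D(a,d(a))}(\zeta)}{\max\{\delta,|\zeta-a|\}^2}.$$

The mean of $G(z_0,\cdot)$ over $|\zeta|=r$ is at most $\log(1/r)\le(1-r)/r$. By superharmonicity, its mean over a circle in $\mathbb D$ centred at $a$ is at most $G(z_0,a)$. Integrating in polar coordinates and using (8),
$$V(z_0)\le\Big(4+\sum_{a\in Z}G(z_0,a)\Big)\int_0^1\frac{t\,dt}{\max\{\delta,t\}^2}\le(4+n^2\log\Lambda)(1+\log\Lambda).$$

Now (10) gives $w(z_0)\le Cn^{51}\ell^4$. The point $z_0$ was arbitrary, and $h$ does not depend on it. Therefore
$$\|h^{\pm1/2}\|\le\exp(Cn^{51}\ell^4)\quad\text{on }\mathbb D.\tag{11}$$

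**Step 4: the partition.** Take $z_0=0$, and let $Z'=(Z\cap D(0,\frac34))\cup\{0\}$. By (8), $\#Z'\le Cn^2\ell$. For $|x|\le\frac12$ we have
$$\max\{\delta,\operatorname{dist}(x,Z')\}\le2\rho(x).$$
Apply Lemma 8 to $[-\frac12,\frac12]$ with $Z'$, $4P$ and $\delta$. It gives at most $Cn^{26}\ell^3$ intervals, each of length at least $\delta/(8P)$ and with $D_I\subset D(m_I,\rho(m_I)/P)$. Theorem 1 follows from (9) and (11). ∎

## 6. Proof of Theorem 2

**(a)** The vector $(y,y'/\lambda,\dots,y^{(n-1)}/\lambda^{n-1})$ solves a system of norm at most $2n\lambda$. Apply Theorem 1, fix one of its intervals $J$, and put $f_j=T_{1j}$.

The entries of $T$ satisfy $\lambda T_{k+1,j}=T_{kj}'+\theta_j'T_{kj}$, and each column has norm at least $1/\|T^{-1}\|$. Cauchy's estimates on $n$ nested discs therefore give
$$\sup_{D(z,r)}|f_j|\ge\exp(-(n\ell)^C)\tag{12}$$
for every disc $D(z,r)\subset D_J$ with $r\ge(2n\lambda)^{-O(1)}$. Also $|f_j|\le\exp((n\ell)^C)$ on $D_J$. By Jensen's formula, the $f_j$ have at most $(n\ell)^C$ zeros in $D(m_J,|J|)$.

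Apply Lemma 8 to $J$ with $P=4$, $\delta=1/(20n\lambda)$, and $Z$ consisting of these zeros and $m_J$. Each resulting interval satisfies $D(m_I,4|I|)\subset D(m_J,|J|)$, and falls into one of two cases.

*Case 1: no $f_j$ vanishes on $D(m_I,4|I|)$.* Apply Harnack's inequality to $\log(\sup_{D_J}|f_j|/|f_j|)$ and use (12). On $D_I$ this gives $\big|\log|f_j|\big|\le(n\ell)^C$ and $|f_j'/f_j|\le(n\ell)^C/|I|$. Take $\psi_j=\theta_j+\log f_j$. The matrix in the statement is $T\operatorname{diag}(1/f_j)$, so all the bounds hold.

*Case 2: $4|I|\le\delta$.* The fundamental matrix equal to $1$ at $m_I$ stays within $0.1$ of $1$ on $D_I$. Take the solutions with initial vectors $e_1,e_1+e_2,\dots,e_1+e_n$. Their first components stay within $0.15$ of $1$, and their logarithms serve as the $\psi_j$.

**(b)** Let $k=\lfloor\log\lambda\rfloor$, and consider
$$y''+\lambda^2e^{-k}\sin(kt)\,y=0 .$$
Put $\sigma=(\lambda^2ke^{-k})^{-1/3}\le\lambda^{-1/3}$. Near any $t_0\in\frac\pi k\mathbb Z$, the substitution $t=t_0\pm\sigma x$ gives
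$$y_{xx}+\frac{\sin(k\sigma x)}{k\sigma}\,y=0 .$$
As $\lambda\to\infty$ this converges, locally uniformly, to Airy's equation $y_{xx}+xy=0$.

Every nonzero solution of Airy's equation has a complex zero. Otherwise Hadamard's theorem would make it $e^{\psi}$ with $\psi$ a polynomial, and $\psi''+\psi'^2+x=0$ is impossible by degrees. By Hurwitz's theorem and compactness of the unit sphere of initial data, for large $\lambda$ every solution of our equation vanishes within $C\lambda^{-1/3}$ of every $t_0$.

So if $D_I$ carries a zero-free solution, then $|I|\le\operatorname{dist}(t,\frac\pi k\mathbb Z)+C\lambda^{-1/3}$ for all $t\in I$. The number of intervals is therefore at least
$$\int_{-1/2}^{1/2}\frac{dt}{\operatorname{dist}(t,\frac\pi k\mathbb Z)+C\lambda^{-1/3}}\ge c\log^2\lambda .\qquad∎$$

## 7. Proof of Theorem 3

The algorithm does not compute the harmonic metric. Theorem 1 guarantees that the linear equation $X'=[A,X]$ has a nonoscillatory solution with distinct eigenvalues. The algorithm finds an approximation to such a solution and uses its eigenvectors.

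We use three standard polynomial-time operations [23, 24]:

- exact linear algebra over $\mathbb Q(i)$ and $\mathbb Q(i)(x)$;
- approximation of all complex roots of a polynomial to a given number of bits;
- deciding, by Sturm sequences, whether a real rational polynomial is positive or nonnegative on an interval.

We also use the root separation bound [23]: distinct roots of an integer polynomial of bit length $b$ are at least $2^{-b^{O(1)}}$ apart.

### 7.1 Two preliminary lemmas

**Lemma 9.** *There is $N_0=L^{O(1)}$, with $N_0\ge L$, and a partition of $[0,1]$ into at most $N_0$ dyadic intervals $I$ of length at least $2^{-N_0}$, with the following property. On each $D_I$, $A$ is holomorphic and has a fundamental matrix $T_0\operatorname{diag}(e^{\theta_j})$ with holomorphic factors and $\|A\|,\|T_0^{\pm1}\|\le2^{N_0}$.*

*Proof.* Let $q\in\mathbb Z[i][t]$ be the product of the reduced denominators. Root separation for $t(t-1)q\bar q$ shows that the poles of $A$ are at distance at least $\delta=2^{-L^{O(1)}}$ from $[0,1]$.

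Apply Lemma 8 with $Z$ the set of poles and $P=2$. It gives $L^{O(1)}$ intervals $J$ with $\delta/4\le|J|\le\frac12\operatorname{dist}(m_J,Z)$. On the closure of $D(m_J,|J|)$ we then have $\|A\|\le2^{L^{O(1)}}$. Apply Theorem 1 to each $|J|A(m_J+|J|x)$. ∎

Call a dyadic interval *good* if it lies in an interval of this partition. Its disc then lies in the disc of that interval.

**Lemma 10.** *Let $f$ be a polynomial in $m$ variables, of degree at most $D$ in each, and let $\|f\|$ be the largest modulus of a coefficient. If $\omega$ is uniform in $\{1,\dots,S\}^m$, then with probability at least $1-mD/S$,*
$$|f(\omega)|\ge\big((D+1)(S+1)^D\big)^{-m}\|f\| .$$

*Proof.* Let $m=1$. The Lagrange basis polynomials for any $D+1$ points of $\{1,\dots,S\}$ have coefficients of modulus at most $(S+1)^D$. So the inequality fails at no more than $D$ points. For larger $m$, expand $f$ in powers of the last variable, apply the induction hypothesis to a coefficient of norm $\|f\|$, and then use the case $m=1$. ∎

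### 7.2 The algorithm

Start with $I=[0,1]$. Run the trial below on $I$. If it fails, bisect $I$ and treat both halves in the same way.

Put $a(x)=|I|A(m_I+|I|x)$, $\ N=N_0+p+\log_2(1/|I|)$ and $d=N^{C_1}$, where $C_1$ is a large absolute integer. Let $\hat a$ be the Taylor polynomial of $a$ of degree $d$ at $0$.

1. On matrix polynomials of degree at most $d$, define the Hermitian form
$$Q(X)=\|X\|_2^2+4^d\|X'-[\hat a,X]\|_2^2,$$
where $\|\cdot\|_2$ is the Euclidean norm of the coefficient list. Compute a $Q$-orthogonal basis $X_1,\dots,X_{n^2}$ of the $Q$-orthogonal complement of $\{X:X(0)=0\}$. Scale it by powers of two so that $1\le Q(X_k)\le4$.
2. Let $S$ be the least power of two with $S\ge8n^4$. Draw $\omega$ uniformly from $\{1,\dots,S\}^{n^2}$, and put $X=\sum\omega_kX_k$.
3. Approximate the eigenvalues of $X(0)$ to within $2^{-d}$ by $\hat\xi_1,\dots,\hat\xi_n\in\mathbb Q(i)$. Fail if two coincide. Otherwise put
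$$\hat\Pi_j(x)=\prod_{k\ne j}\frac{X(x)-\hat\xi_k}{\hat\xi_j-\hat\xi_k}.$$
4. Let $b$ be $1$ plus the sum of the absolute values of the real and imaginary parts of all coefficients of all $\hat\Pi_j'$. Let $S'$ be the least power of two with $S'\ge2000n^4b$. Draw $v\in\mathbb C^n$ with real and imaginary parts independent and uniform in $\{1,\dots,S'\}$. Let $T$ have columns $\hat\Pi_jv$.
5. Fail if $\det T$ vanishes somewhere on $[-\frac12,\frac12]$. Otherwise compute $B=T^{-1}(aT-T')$ and its diagonal part $R$. Accept if the Frobenius norm of $T(B-R)T^{-1}$ is at most $2^{-p}|I|$ on $[-\frac12,\frac12]$, and fail if not.

A trial takes $N^{O(1)}$ bit operations, and the tests in step 5 are exact. The matrix $T\exp(\int R)$ solves the system with coefficient $a-T(B-R)T^{-1}$. So, after rescaling to $I$, every accepted output satisfies Theorem 3(a).

**Lemma 11.** *On a good interval, the trial accepts with probability at least $3/4$.*

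*Proof.* Call a quantity *moderate* if its norm is at most $d^{N^\alpha}$, and *negligible* if its norm is at most $2^{-d}d^{N^\alpha}$. Here $\alpha$ is an absolute constant, independent of $C_1$, which may increase from one use to the next. A product of $N^{O(1)}$ moderate quantities is moderate.

Only finitely many values of $\alpha$ occur below. We can therefore choose $C_1$ so that every negligible quantity that occurs is smaller than the reciprocal of every moderate one. Bounds on functions refer to $[-\frac12,\frac12]$ unless stated otherwise.

*The eigenvalues of $X(0)$ are separated.* In the variable $x$, the matrix $T_0\operatorname{diag}(1,\dots,n)T_0^{-1}$ solves $X'=[a,X]$ exactly. Both it and $a$ are moderate on $|x|<2$.

Let $X_*$ be its Taylor polynomial of degree $d$. By Cauchy's estimates, $X_*$ is moderate and $X_*'-[\hat a,X_*]$ is negligible on $|x|\le1$. By Parseval's identity, $Q(X_*)$ is moderate. The $Q$-orthogonal projection of $X_*$ onto the span of the $X_k$ thus has moderate coordinates, and it has the same value at $0$ as $X_*$.

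Let $f(\omega)$ be the discriminant of the characteristic polynomial of $\sum\omega_kX_k(0)$. It is a polynomial of degree at most $n^2$ in $n^2$ variables. We have just shown that $|f|\ge1$ at a moderate point, so $1/\|f\|$ is moderate. By Lemma 10, $1/f(\omega)$ is moderate with probability at least $7/8$. Assume this event.

Since $Q(X)\le4n^2S^2$, the coefficients of $X$ are moderate and $E=X'-[a,X]$ is negligible. The eigenvalues of $X(0)$ are then moderate, and so the reciprocals of their differences are moderate. Consequently $b$, $S'$, $v$, $T$ and $T'$ are moderate.

*The eigenvalues stay separated.* As long as each eigenvalue $\xi_j(x)$ of $X(x)$ has moved by less than a quarter of the smallest initial gap, its spectral projection $\Pi_j(x)$ is moderate, by the Lagrange formula. Moreover,
$$\xi_j'=\operatorname{tr}(\Pi_jX')=\operatorname{tr}(\Pi_jE)$$
is negligible. By continuity, $\xi_j(x)-\hat\xi_j$ is negligible on the whole interval. Hence so is $\Pi_j-\hat\Pi_j$.

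*The matrix $T^{-1}$ is moderate.* Fix $j$ and $x$. Since $\operatorname{tr}\hat\Pi_j(x)$ is close to $1$, some entry of $\hat\Pi_j(x)$ has modulus at least $1/(2n)$. The event $|\hat\Pi_j(x)v|\le2$ confines one coordinate of $v$, given the others, to a disc of radius $4n$. Its probability is at most $81n^2/S'^2$.

The function $\hat\Pi_jv$ is $2nS'b$-Lipschitz. Take a union bound over $j$ and over a grid of spacing at most $1/(2nS'b)$ with at most $3nS'b$ points. Outside an event of probability $243n^4b/S'\le1/8$, we have $|\hat\Pi_j(x)v|\ge1$ for all $j$ and $x$.

Then $|\Pi_jv|\ge\frac12$. If $w=\sum c_j\Pi_jv$, then $|c_j|\le2|\Pi_jw|$. So the matrix with columns $\Pi_jv$ has a moderate inverse. It differs negligibly from $T$, so $T^{-1}$ and $B$ are moderate.

*The matrix $B$ is almost diagonal.* Let $\Xi=\operatorname{diag}(\hat\xi_j)$. The polynomial $F=XT-T\Xi$ is negligible and has degree at most $nd$. By Markov's inequality for polynomials, $F'$ is negligible too. The matrix $\Psi=T^{-1}XT=\Xi+T^{-1}F$ satisfies
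$$\Psi'=[B,\Psi]+T^{-1}ET .$$
Hence $[B,\Xi]$ is negligible. Dividing its entries by $\hat\xi_k-\hat\xi_j$ shows that $B-R$ is negligible. Since $2^p/|I|$ is moderate, the trial accepts. ∎

### 7.3 Running time and forward error

**(a)** Fewer than $N_0$ dyadic intervals fail to be good, since they are the internal nodes of a binary tree with at most $N_0$ leaves.

Each interval of Lemma 9 has $2^k$ descendants $k$ generations down. By Lemma 11, each of these is tried with probability at most $4^{-k}$. The expected cost is therefore at most
$$N_0\sum_{k\ge0}2^{-k}(N_0+p+k)^{O(1)}=(L+p)^{O(1)} .$$
By restarting whenever twice this bound is exceeded, we also ensure that the output always has polynomial size.

**(b)** Run (a) with tolerance at most $2^{-p-2}\Gamma^{-2}$, and let $\tilde U$ be the propagator of $\tilde A$. Duhamel's formula and Gronwall's inequality give
$$\|\tilde U(t,s)\|\le2\Gamma e^{g(t)-g(s)},\qquad\|\tilde U(1,0)-U(1,0)\|\le2^{-p-1}e^{g(1)} .$$

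The matrix $\tilde U(1,0)$ is a product of polynomially many factors, say $m$. The factor for a piece $[s,t]$ is
$$T(t)\operatorname{diag}\big(e^{\int_s^tr_j}\big)T(s)^{-1}.$$
Each integral can be computed to any absolute precision in polynomial time: subdivide according to the poles of $r_j$, as in the proof of Lemma 9, and integrate Taylor series.

The matrices $T(s)$ and $T(t)$ are invertible and of polynomial bit length, so their condition numbers have polynomially many bits. Factor out a power of two comparable to the largest exponential. Each factor can then be computed with relative error $2^{-k}$ in norm, in time polynomial also in $k$.

The product of these approximations differs from $\tilde U(1,0)$ by at most
$$\big((1+2^{-k})^m-1\big)(2\Gamma)^me^{g(1)} .$$
This is at most $2^{-p-1}e^{g(1)}$ for some $k=O(p+m\log2\Gamma)$. ∎
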